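\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pro}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\PGL}{\mathrm{PGL}_3}
\newcommand{\SL}{\mathrm{SL}_3}
\newcommand{\Sd}{\mathfrak S_\delta}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Severi Varieties of General Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Severi variety of irreducible plane curves of degree $d\ge7$ with $\delta$ nodes is rational if $3\delta\le d(d+3)/2$, because the nodes can then be assigned freely. We prove that this classical bound is sharp in every large degree. For any constant $C$ and all large $d$, if $0<3\delta-d(d+3)/2\le Cd$, then the quotient of the Severi variety by $\PGL$ is of general type. In particular the Severi variety is not unirational. We write down pluricanonical forms explicitly and estimate their order at every divisorial valuation. No description of the boundary of the Severi variety is needed.
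\end{abstract}

\maketitle

\section{Introduction}

Let $V_{d,\delta}$ be the Severi variety of irreducible complex plane curves of degree $d$ with $\delta$ nodes and no other singularities. Tropical geometry studies it through the valuations of its function field. Yang \cite{Yang} asked for an explicit description of the resulting tropical Severi variety. She described part of it by means of initial degenerations, which are supported on translates of subtori. For one node there is a complete description \cite{DFS}, and it comes from a rational parametrization of the discriminant. Behind the tropical question there is therefore a much older one: can the general $\delta$-nodal curve of degree $d$ be written down with free parameters? That is, is $V_{d,\delta}$ unirational?

This question underlies Severi's approach to the moduli of curves; see \cite[\S2.1]{Verra} for its history. A double point at an assigned position imposes three linear conditions. If $d\ge7$ and
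\begin{equation}\label{eq:classical}
3\delta\le d(d+3)/2,
\end{equation}
then the nodes can be assigned in general position \cite{AC}, and $V_{d,\delta}$ is rational. When \eqref{eq:classical} fails, the nodes are in special position and determine the general curve \cite{Treger}. The examples of non-unirational $V_{d,\delta}$ that we know in the literature lie very far from this bound. They dominate the moduli space $\mathcal M_g$ or a universal Picard variety over it \cite{HM,EH,BFV}, so their genus satisfies $g\le 3d/2-3$. At the bound \eqref{eq:classical} the genus is about $d^2/3$. Diaz and Harris \cite{DH} computed the canonical class of a partial compactification of $V_{d,\delta}$, and Lozano Huerta and Ryan \cite{LR} studied its divisors through the position of the nodes. Such computations do not see the remaining boundary divisors of a complete smooth model.

The group $\PGL$ acts on $V_{d,\delta}$, so the Kodaira dimension of interest is that of the birational quotient $M_{d,\delta}=V_{d,\delta}/\PGL$. We show that it jumps from $-\infty$ to the maximum as soon as \eqref{eq:classical} fails.

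\begin{thm}\label{thm:main}
For every $C>0$ there is $d_0$ with the following property. If $d\ge d_0$ and
$$0<3\delta-\frac{d(d+3)}2\le Cd,$$
then $M_{d,\delta}$ is of general type.
\end{thm}

\begin{cor}\label{cor:main}
In this range $V_{d,\delta}$ is neither unirational nor rationally connected, and every rational curve through a very general point of it lies in the closure of a $\PGL$-orbit. For all large $d$, the least $\delta$ for which $V_{d,\delta}$ is not unirational is $\lfloor d(d+3)/6\rfloor+1$.
\end{cor}

We do not settle the cases in which $3\delta-d(d+3)/2$ is of larger order than $d$, and we make no attempt to compute $d_0$.

The proof starts from the inequality $5<3\sqrt3$. The residue form of the equations of the nodes has degree about $-3d$ in each node, and a pole of order $5/2$ where two nodes merge into a tacnode. The interpolation determinant of the nodes has degree about $d/\sqrt3$ in each node, and a zero of order $1/2$ there. Five copies of it cancel the pole and leave some degree to spare. We multiply a small power of such a product by a form pulled back from the positions of the nodes (\S\ref{sec:main}).

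The difficulty is to control all the other divisorial valuations, including those centered at non-reduced curves. This is done by the three inequalities of Theorem \ref{thm:estimates}. The third is a stability property of $\Pro^2$. It is modelled on Berman's Gibbs stability \cite{Berman}, in the form for varieties with automorphisms proposed by Andreasson, Berman and Svensson \cite{ABS}, and on the divisors of basis type of Fujita and Odaka \cite{FO}. We prove what we need directly.

\section{Preliminaries}

Put $N_k=(k+1)(k+2)/2$, and let $H_k(R)$ be the module of polynomials in $x,y$ of degree at most $k$ over a ring $R$. We fix $C$, write $V=V_{d,\delta}$ and $M=M_{d,\delta}$, and put
$$n=N_d-1-\delta,\qquad c=3\delta-\frac{d(d+3)}2=2\delta-n.$$
We assume that $1\le c\le Cd$ and that $d$ is large. Thus $\delta=d^2/6+O(d)$ and $N_d\le3\delta$. Constants in $O(\cdot)$ depend only on $C$, and those in $O_\zeta(\cdot)$ also on a parameter $\zeta$. Neither these constants nor the lower bounds on $d$ will depend on a valuation.

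\subsection{Severi varieties}
Let $\Sigma\subset|\OO_{\Pro^2}(d)|\times(\Pro^2)^\delta$ be the variety of tuples $(f,p_1,\dots,p_\delta)$, where $f\in V$ and the $p_i$ are its nodes. We use the following known facts.
\begin{itemize}
\item The nodes impose independent conditions on curves of degree $d$. Hence $\Sigma$ is smooth of dimension $n$, and is locally cut out transversally by the $3\delta$ equations $f(p_i)=f_x(p_i)=f_y(p_i)=0$.
\item $V$ is irreducible and the monodromy group of the nodes is the symmetric group $\Sd$ \cite{Harris}. Hence $\Sigma$ is irreducible.
\item If $d(d+3)/6\le\delta\le\binom{d-1}2$ and $(d,\delta)\ne(6,9)$, then the map $V\to\Sym^\delta\Pro^2$ given by the nodes is birational onto its image \cite{Treger}.
\end{itemize}

By the last fact, some $n$ of the $2\delta$ affine coordinates of the nodes form a transcendence basis of $\C(\Sigma)$. By symmetry, \emph{any $\delta-c$ nodes of the general curve are general points of the plane.} It follows that $\Sd\times\PGL$ acts freely on an open subset of $\Sigma$. Indeed, a nontrivial projectivity permuting the nodes would fix at most three of them. It would then carry five nodes to five other nodes, which is impossible for ten general points.

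The field $F=\C(\Sigma)^{\PGL}$ is therefore Galois over $\C(M)$ with group $\Sd$. Using $p_1,\dots,p_4$ as a frame, we see that $\Sigma$ is birational to the product of $\PGL$ with a model of $F$. Multiplication by a power of the bi-invariant volume form of $\PGL$ identifies rational $m$-canonical forms on $M$ with $(\Sd\times\PGL)$-invariant ones on $\Sigma$.

\subsection{Four invariant sections}\label{sec:sections}
We consider sections of powers of $K_\Sigma$, twisted by the hyperplane bundles of the factors. The twists are called the degrees in $f$ and in the $p_i$. Each section below is $\SL$-invariant and not identically zero. Fractional powers are formal: they make sense, and are $\Sd$-invariant, after raising to a sufficiently divisible power.

\smallskip
\emph{The form $s$.} For each $j$ choose two other indices $k$. The two forms $\det(p_j,dp_j,p_k)$ generically span the cotangent space of the $j$th plane. Choose $n$ of these $2\delta$ forms whose exterior product is nonzero on $\Sigma$. Let $I$ be the set of those $j$ for which both forms are chosen, so $|I|\ge\delta-c$. For $j\in I$, replace their product by the invariant section $dx_j\wedge dy_j$ of $K_{\Pro^2}(3)$. Call the resulting $n$-form $s_0$, and let $s$ be the geometric mean of its $\Sd$-translates. It has degree $0$ in $f$ and degree $3+O(1/d)$ in each $p_i$.

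\smallskip
\emph{The form $\rho$.} The bundle of $1$-jets of $\OO_{\Pro^2}(d)$ has determinant $\OO_{\Pro^2}(3d-3)$. So adjunction gives a nowhere vanishing $n$-form $\rho$, of degree $1-c$ in $f$ and $6-3d$ in each $p_i$. Work in the affine chart where $p_i=(x_i,y_i)$ and $f$ has constant term $1$. There, up to sign, $\rho$ is the product of the differentials of $n$ of the coordinates, divided by the complementary minor of the Jacobian matrix of the $3\delta$ equations. Any nonzero minor can be used.

\smallskip
\emph{The function $h$.} The adjugate of the $3\times3$ Hessian matrix of $f$ at $p_i$ is $h_i\,p_ip_i^T$. In the affine chart, $h_i$ is the determinant of the $2\times2$ Hessian matrix $\Hess_i$. The product $h=\prod h_i$ has degree $2\delta$ in $f$ and $2d-6$ in each $p_i$.

\smallskip
\emph{The function $D$.} Let $\mu=d/\sqrt3+O(1)$ be the largest integer with $N_\mu\le\delta-c$. For each set $T$ of $N_\mu$ nodes, let $D_T$ be the determinant of the evaluation of the monomials of degree $\mu$ on $T$. The geometric mean $D$ of the $D_T$ has degree $0$ in $f$ and degree $\mu N_\mu/\delta=d/\sqrt3+O(1)$ in each $p_i$.

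\subsection{Valuations}\label{sec:val}
Let $K$ be a function field over $\C$ with a divisorial valuation $v:K^*\to\Q$. Let $\OO$ be the valuation ring and $\varpi$ a uniformizer. A bar denotes reduction modulo $\varpi$. The valuation of a vector or polynomial is the least valuation of a coefficient, and we say \emph{primitive} if it is $0$. Lengths of $\OO$-modules are normalized by $\len(\OO/z\OO)=v(z)$.

Let $\Omega\subset\Omega_{K/\C}$ be the free $\OO$-module generated by the forms $dz/z$. Its dual $\Theta$ consists of the \emph{logarithmic} derivations, those with $v(\theta z)\ge v(z)$ for all $z$. We measure the valuation of a differential form with respect to $\Omega$, as in \cite{Temkin}. This is unchanged by finite extensions of $K$. If $v(K^*)=\Z$, then an $m$-canonical form is regular along the corresponding divisor exactly when its valuation is at least $m$.

\begin{prop}\label{prop:gauge}
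Let $v_0$ be a divisorial valuation of $\C(M)$ with value group $\Z$. It extends to a divisorial valuation $v$ of a finite extension $K$ of $\C(\Sigma)$, with the following properties.
\begin{enumerate}
\item In the affine chart, $p_i\in\OO^2$ and $f\in H_d(\OO)$.
\item For every valued extension $K'$ of $K$ and every $g\in\mathrm{GL}_3(K')$,
\begin{equation}\label{eq:ss}
\sum_{i=1}^\delta v\bigl(g\cdot(1,x_i,y_i)^T\bigr)\le\frac\delta3\,v(\det g).
\end{equation}
\item An $m$-canonical form on $M$ and the corresponding invariant form on $\Sigma$ have the same valuation.
\end{enumerate}
\end{prop}

\begin{proof}
Let $t$ be a uniformizer of $v_0$. The strict henselization of $\C(M)$ has trivial Brauer group, and its finite extensions are generated by roots of $t$. So there is a finite extension $K_0$ of $\C(M)$, with an unramified extension of $v_0$, for which the following holds. The compositum $F_1=FK_0$ is $K_0(t^{1/e})$. A generator $\tau$ of its Galois group acts on $F$ as a permutation $\pi$ of order $e$. The generic point of $\Sigma/\PGL$ is represented by a curve whose nodes $q_i\in\Pro^2(F_1)$ satisfy $\tau q_i=q_{\pi(i)}$. Represent the $q_i$ by vectors satisfying the same relation.

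For a lattice $\Lambda\subset F_1^3$ put $v_\Lambda(q)=\max\{r:q\in t^r\Lambda\}$ and
$$\Psi(\Lambda)=\sum_i v_\Lambda(q_i)+\frac\delta3\,v(\det\Lambda).$$
For any three indices we have
$$v_\Lambda(q_i)+v_\Lambda(q_j)+v_\Lambda(q_k)+v(\det\Lambda)\le v(\det(q_i,q_j,q_k))<\infty.$$
Hence $\Psi$ attains a maximum. Moreover $\Psi(\Lambda\cap\Lambda')+\Psi(\Lambda+\Lambda')\ge\Psi(\Lambda)+\Psi(\Lambda')$. So by intersecting conjugates we find a $\tau$-stable maximizer $\Lambda$. It has a basis of eigenvectors of $\tau$, that is, a basis
\begin{equation}\label{eq:basis}
t^{r_0}e_0,\quad t^{r_1}e_1,\quad t^{r_2}e_2,\qquad e_l\in K_0^3,\quad r_l\in\tfrac1e\Z.
\end{equation}
Suppose that a $k$-dimensional subspace of the reduction of $\Lambda$ contains more than $k\delta/3$ of the reduced points. Then its preimage in $\Lambda$ has larger $\Psi$, which is impossible. So the reduced configuration is semistable \cite{GIT}.

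Let $p_i^0$ be the point $q_i$ written in the basis \eqref{eq:basis}. Let $u$ be the generic element of $\PGL$, with eight indeterminate entries and one entry $1$. Give $K=F_1(u)$ the Gauss valuation, and apply $u$ to the curve, so that $p_i=up_i^0$. Then (1) and (3) hold. By semistability, some $\SL$-invariant $Q$ of positive multidegree $(k,\dots,k)$ is a unit at $p=(p_i)$. Now (2) follows from $Q(gp)=(\det g)^{k\delta/3}Q(p)$.
\end{proof}

From now on $v$ is the valuation just constructed. Twisted sections are evaluated in the affine chart. We put
$$A=v(s)>0,\qquad b=A/\delta.$$

\subsection{Discrepancies of sets of nodes}
We begin with an elementary form of Izumi's inequality. Logarithmic derivations extend continuously to the completion $\widehat K$.

\begin{lem}\label{lem:izumi}
Let $\Theta'\subset\Theta$ be a submodule that kills a subfield $K'\subset\widehat K$. Let $q\in\widehat\OO^2$, and suppose that the span of $\Theta'q$ has colength $a<\infty$ in $\widehat\OO^2$. Then every primitive $P\in K'[x,y]$ satisfies
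$$v(P(q))\le a\cdot\operatorname{mult}_{\bar q}\bar P\le a\deg P.$$
\end{lem}

\begin{proof}
The span of $\Theta'q$ contains every vector of valuation at least $a$. Hence $v(P_x(q))\ge v(P(q))-a$ and $v(P_y(q))\ge v(P(q))-a$ for all $P\in K'[x,y]$. Some derivative of $P$ of order $\operatorname{mult}_{\bar q}\bar P$ is a unit at $q$.
\end{proof}

For a set $T$ of at most $|I|$ indices put
$$a(T)=v\Bigl(\bigwedge_{i\in T}dx_i\wedge dy_i\Bigr),$$
and for $j\notin T$, $|T|<|I|$, put $a(j|T)=a(T\cup j)-a(T)$. Let $\Theta_T\subset\Theta$ consist of the derivations that kill the field $\C(p_T)$ generated by the nodes in $T$. Then $a(j|T)$ is the colength of $\Theta_Tp_j$ in $\OO^2$. It is therefore nonnegative and nondecreasing in $T$, and
\begin{equation}\label{eq:dist}
a(j|T)\ge2v(p_j-p_i)\qquad(i\in T).
\end{equation}
The remaining factors of $s_0$ lie in $\Omega$, so
\begin{equation}\label{eq:mean}
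\text{the mean of $a(T)$ over the sets with $|T|=|I|$ is at most $A$.}
\end{equation}
We call a set $S$ \emph{$\beta$-free} if $a(j|S\setminus j)\le\beta$ for all $j\in S$. A subset of a $\beta$-free set is $\beta$-free.

\begin{lem}\label{lem:sets}
\begin{enumerate}
\item There are $\beta_1\ge\dots\ge\beta_{|I|}\ge0$ in $v(K^*)$ with $\sum\beta_k\le A$, and $\beta_k$-free sets $S_k$ with $|S_k|=|I|-k+1$. In particular $\beta_k\le A/k$.
\item There is a partition $\{1,\dots,\delta\}=R_1\sqcup R_2$ for which the numbers
$$\alpha_j=a(j|R_1\setminus j)+a(j|R_2\setminus j)$$
satisfy $\sum_j\alpha_j\le6A$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $S_1$ with $|S_1|=|I|$ and $a(S_1)\le A$. Let $\beta_k$ be the largest of the numbers $a(j|S_k\setminus j)$, and remove an index that attains it to get $S_{k+1}$.

(2) Let $\bar a(l)$ be the mean of $a(T)$ over $|T|=l$. The mean of $a(j|T)$ over $|T|=l$ and $j\notin T$ is $\bar a(l+1)-\bar a(l)$. It is nondecreasing in $l$, so it is at most $A/(|I|-l)$ by \eqref{eq:mean}. For $l\le\delta/2+1$ this is at most $3b$. Now average over the partitions into two halves.
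\end{proof}

\section{Intermediate estimates}

In this section we bound $v(\rho)$ and $v(D)$ from below. The numbers defined so far do not change if we adjoin a root of $t$ to $K$, and we do so whenever a power $t^r$ is needed.

\subsection{Separating polynomials}
Let $J_i=\OO^3$ be the module of $1$-jets $(P,P_x,P_y)(p_i)$. We call its last two summands the \emph{gradient part}. Suppose that for each $i$ we have chosen $Y_i$ to be the simple point $p_i$ or the double point at $p_i$, of length $1$ or $3$. A \emph{separator of $i$ in $R$} is a polynomial $G\in\OO[x,y]$ that vanishes on $Y_j$ for all $j\in R\setminus i$. Its \emph{order} is $v(G(p_i))$.

\begin{lem}\label{lem:sep}
\begin{enumerate}
\item If $R$ is $\beta$-free and the $Y_i$, $i\in R$, have total length at most $N_k$, then every $i\in R$ has a separator in $R$ of degree at most $k$ and order at most $k\beta$.
\item If $G\in\OO[x,y]$ and $v(G(p_i))\le r$, then the image of $G\cdot H_1(\OO)$ in $J_i$ contains $t^{2r}J_i$.
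\item Suppose that every $i\in R$ has a separator in $R$ of degree at most $k$ and order at most $r$. Then every $j\notin R$ has a separator in $R\cup j$ of degree at most $k+3$ and order at most $2r+2\max_{i\in R}v(p_j-p_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), choose a primitive separator with coefficients in $\C(p_{R\setminus i})$ and use Lemma \ref{lem:izumi}. For (2), compute the jets of $G$, $(x-x_i)G$ and $(y-y_i)G$.

For (3), let $G_i$ be the given separators. By (2) we can write $t^{2r}=G_0+\sum_{i\in R}G_il_i$, where $l_i\in H_1(\OO)$ and $G_0$ vanishes on every $Y_i$ with $i\in R$. One of these terms has valuation at most $2r$ at $p_j$. If it is $G_0$, we are done. If it is $G_il_i$, multiply it by $(x-x_i)^2$ or $(y-y_i)^2$.
\end{proof}

\subsection{The Hessians}
Put $C_1=10^5$, and call a node \emph{ordinary} if $v(h_i)\le C_1db$. In the next proof we differentiate the curve with respect to its singular points, an idea familiar from \cite{EL}.

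\begin{lem}\label{lem:hess}
At least $\delta/100$ of the nodes are ordinary.
\end{lem}

\begin{proof}
Suppose not. We may assume that $v(\varpi)\le b$. Take $S=S_{\lceil\delta/200\rceil}$. This set is $\beta$-free with $\beta\le200b$, and we have $|S|\ge0.99\delta$ and $3|S|\le N_{d-1}$. Put $r=C_1db/2$ and $r'=r-2d\beta$, so that $r'\ge49600\,db$.

\emph{Step 1: most nodes can move while $f$ is almost fixed.}
At least $0.98\delta$ nodes $i\in S$ are not ordinary. For each of them there is a primitive vector $\xi_i\in\OO^2$ with $\Hess_i\xi_i\equiv0\bmod t^r$. Choose $\theta_i\in\Theta_{S\setminus i}$ with $\theta_ip_i=t^\beta\xi_i$, and let it act on the coefficients of $f$. Differentiating $f(p_j)=0$ and $\nabla f(p_j)=0$ gives
$$(\theta_if)(p_j)=0,\qquad\nabla(\theta_if)(p_j)=-\Hess_j\theta_ip_j\equiv0\bmod t^r\qquad(j\in S).$$
By Lemma \ref{lem:sep}(1),(2), the cokernel of $H_d(\OO)\to\bigoplus_{j\in S}J_j$ is killed by $t^{2d\beta}$. So $\theta_if$ is congruent modulo $t^{r'}$ to an element of the kernel. The kernel has rank $w=N_d-3|S|\le0.03\delta$. Any $w+1$ of its elements satisfy a linear relation over $\OO$ in which some coefficient is $1$. Consequently, for at least $0.95\delta$ indices $i\in S$ there is $\theta\in\Theta$ with
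\begin{equation}\label{eq:slide}
\theta f\equiv0\bmod t^{r'},\qquad\theta p_i=t^\beta\xi_i.
\end{equation}

\emph{Step 2: $f$ is small on a tube through each such node.}
Apply the ring homomorphism $\exp(z\theta):\OO\to\OO[[z]]$ to $f(p_i)=0$ and $\nabla f(p_i)=0$. It fixes $f$ modulo $t^{r'}$. So $f$ and $\nabla f$ vanish modulo $t^{r'}$ along the arc
$$\exp(z\theta)p_i=p_i+t^\beta(\xi_iz+\cdots),$$
where the omitted terms have coefficients in $\OO$. Substitute $z=t^{r'/100}z_1$ and discard the terms of degree at least $100$. This gives a polynomial arc $\gamma(z_1)$ with the same property. Complete $\xi_i$ to a basis $\xi_i,\xi'$ of $\OO^2$, and put
$$\Phi(z_1,z_2)=\gamma(z_1)+t^{r'/2}z_2\xi'.$$
Then $\Phi(0,0)=p_i$ and $v(f\circ\Phi)\ge r'$. The Jacobian determinant of $\Phi$ has valuation $\beta+0.51r'$.

\emph{Step 3: these nodes almost lie on a curve of low degree.}
Spread $\OO$ out to a smooth variety, and let $\mathcal J$ be the multiplier ideal of $0.52\operatorname{div}(f)$ on $\Pro^2_\OO$. Put $k=\lceil0.52d\rceil$. By relative Nadel vanishing \cite[Ch.~9]{Laz}, the higher cohomology of $\mathcal J(l)$ vanishes for $l+3>0.52d$. So $\mathcal J(k)$ is globally generated, by Castelnuovo--Mumford regularity. Since $f$ is primitive, $\mathcal J$ is trivial at the generic point of the special fiber. Hence $\mathcal J(k)$ has a primitive section $G\in H_k(\OO)$.

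The function $|G|^2/|f|^{1.04}$ is locally integrable. Changing variables by the generically finite map $\Phi$, and looking along $\varpi=0$, we get
$$v(G\circ\Phi)+\beta+0.51r'+v(\varpi)>0.52\,v(f\circ\Phi).$$
Therefore $v(G(p_i))\ge r'/100-\beta-b>k\beta$ for every $i$ as in \eqref{eq:slide}.

We have $N_k<0.82\delta$, so we can choose $N_k$ such indices. By Lemma \ref{lem:sep}(1), the evaluation map $H_k(\OO)\to\OO^{N_k}$ at these nodes has cokernel killed by $t^{k\beta}$. In particular it is injective. It follows that $G$ is divisible by $\varpi$, a contradiction.
\end{proof}

From now on $Y_i$ is simple if the node $i$ is ordinary, and double otherwise. Let $\zeta>0$ be small, and let $d$ be large in terms of $\zeta$.

\begin{lem}\label{lem:all}
There is $C_2=C_2(\zeta)$ such that every $j$ has a separator $G_j$ in the set of all nodes, of degree at most $0.999d$ and order at most $C_2db+\zeta d\alpha_j$. It is defined over the field $K$ of Proposition \ref{prop:gauge}.
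\end{lem}

\begin{proof}
Put $\xi=\zeta^2/9$ and $R=S_{\lceil\xi\delta/2\rceil}$. Then $R$ is $\beta$-free with $\beta\le2b/\xi$, and its complement $B$ has at most $\xi\delta$ elements. By Lemma \ref{lem:hess}, the $Y_i$ have total length at most $2.98\delta\le N_k$, where $k=\lfloor0.997d\rfloor$. By Lemma \ref{lem:sep} and \eqref{eq:dist}, every $j$ has a separator $G'_j$ in $R\cup j$ of degree at most $k+3$ and order at most $2d\beta+\alpha_j$.

For $l=1,2$, choose a primitive polynomial $Q_l$ over $\C(p_{R_l\setminus j})$, of degree at most $\sqrt\xi\,d$, that vanishes at the nodes in $(B\cap R_l)\setminus j$. By Lemma \ref{lem:izumi}, $Q_1Q_2$ has valuation at most $\sqrt\xi\,d\alpha_j$ at $p_j$. Take $G_j=G_j'\,(Q_1Q_2)^2$ and $C_2=4/\xi$.
\end{proof}

\subsection{Polynomials that are small on discs}\label{sec:discs}
Let $S$ be a set of indices, and let $\beta$ and $w_i$ ($i\in S$) be rational numbers with $0\le w_i\le\beta$. For a polynomial $P$, let $v_i(P)$ be the valuation of the polynomial $P(p_i+t^\beta Z)$ in a pair of new variables $Z$. Note that $v(P(p_i))\ge v_i(P)$. Put
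$$\Lambda_k(r)=\{P\in H_k(\OO):v_i(P)\ge kw_i-r\text{ for all }i\in S\},\qquad \ell_k(r)=\len\bigl(H_k(\OO)/\Lambda_k(r)\bigr).$$
The next lemma compares different degrees, with an error that does not depend on the number of discs. Its proof combines a count of leading monomials, as in \cite{WN}, with the Frobenius decomposition used for test ideals \cite{BMS}.

\begin{lem}\label{lem:frob}
For every $m\ge1$ we have $\ell_m(2\beta)\le(m+2)^3\bigl(\ell_d(0)/d^3+2\beta/d\bigr)$.
\end{lem}

\begin{proof}
Assume that $\beta$ and the $w_i$ lie in the value group, and write $\widehat\OO=\kappa[[\varpi]]$. Up to the factor $v(\varpi)$, both lengths are ranks of finite matrices over $\kappa$. The entries are integer polynomials in finitely many Taylor coefficients of the $p_i$. We can specialize these coefficients to a finite field without changing the two ranks. So we may assume that $\kappa$ is finite.

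Order the monomials by a graded monomial order. The lattice $\Lambda_d(0)$ has a triangular basis $(P_\alpha)_{|\alpha|\le d}$, where $P_\alpha$ has leading exponent $\alpha$. The valuations of the leading coefficients add up to $\ell_d(0)$. For large $k$ put $l=\lfloor k/(d+2)\rfloor$. The $l^2N_d$ polynomials
$$t^{(k-ld)\beta}P_\alpha^l\,x^jy^{j'},\qquad0\le j,j'<l,$$
lie in $\Lambda_k(0)$ and have distinct leading monomials. Complete them by $t^{k\beta}$ times the remaining monomials. This gives
$$\ell_k(0)\le l^3\ell_d(0)+l^2N_d(k-ld)\beta+(N_k-l^2N_d)k\beta,$$
and hence
\begin{equation}\label{eq:limsup}
\limsup_{k\to\infty}\frac{\ell_k(0)}{k^3}\le\frac{\ell_d(0)}{d^3}+\frac{2\beta}d.
\end{equation}

Now extend scalars to the perfection of $\kappa((\varpi))$. Lengths, computed as valuations of determinants, do not change. Let $q$ be a power of the characteristic and $k=q(m+2)$. Each $P\in H_k(\OO)$ is uniquely a sum
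$$P=\sum_{0\le j,j'<q}P_{jj'}^q\,x^jy^{j'},$$
where $P_{jj'}$ ranges over $H_{m'}(\OO)$ for some $m'=m'(j,j')\ge m$. There is a similar expansion $P=\sum Q_{jj'}^q(x-x_i)^j(y-y_i)^{j'}$. Its terms involve disjoint sets of monomials in $Z$, so $v_i(Q_{jj'})\ge v_i(P)/q-2\beta$. The $P_{jj'}$ are $\OO$-linear combinations of the $Q_{jj'}$. Thus $P\in\Lambda_k(0)$ implies $v_i(P_{jj'})\ge mw_i-2\beta$ for all $i,j,j'$. Each of the $q^2$ summands therefore contributes at least $q\,\ell_m(2\beta)$ to the colength, and $\ell_k(0)\ge q^3\ell_m(2\beta)$. Let $q\to\infty$ and use \eqref{eq:limsup}.
\end{proof}

\subsection{Three inequalities}

\begin{thm}\label{thm:estimates}
Let $\zeta>0$ be small and let $d$ be large in terms of $C$ and $\zeta$. There is a number $E=O_\zeta(A)$ such that
\begin{enumerate}
\item $v(\rho)\ge-3dE-O(\zeta)dA$;
\item $v(D)\ge(\mu N_\mu/\delta)E-O(\zeta)dA$;
\item $E\le\frac5{16}A+O(\zeta)A$.
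\end{enumerate}
Moreover there is $\xi_0=\xi_0(\zeta)>0$ such that $E=0$ whenever $b<\xi_0/e$, where $\frac1e\Z$ is the value group in Proposition \ref{prop:gauge}.
\end{thm}

\begin{proof}
\emph{Step 1: reduction to a free set.}
Choose $0<\xi_1\le\zeta/(6(C_1+2C_2))$, and put $\xi_0=\xi_1\exp(-1/\zeta)/2$. The sum of $1/k$ over the integers $k\in[\xi_0\delta,\xi_1\delta]$ exceeds $1/\zeta$, and $\sum\beta_k\le A$. So $k\beta_k\le\zeta A$ for one of these integers. Put $S=S_k$ and $\beta=\beta_k$. Since $\delta-|S|\le c+k\le2k$, we have
\begin{equation}\label{eq:S}
\beta\le b/\xi_0,\qquad\delta-|S|\le2\xi_1\delta,\qquad(\delta-|S|)\beta\le2\zeta A,\qquad3|S|<N_{d-1}.
\end{equation}

Let $\mathcal Q$ be the cokernel of the map
\begin{equation}\label{eq:jac}
H_d(\OO)\oplus\bigoplus_{i=1}^\delta\OO^2\longrightarrow\bigoplus_{i=1}^\delta J_i,\qquad
(P,(\eta_i))\longmapsto\bigl(P(p_i),\,\nabla P(p_i)+\Hess_i\eta_i\bigr)_i.
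\end{equation}
As $f$ is in the kernel and has constant term $1$, this is also the cokernel of the Jacobian matrix that defines $\rho$. Some maximal minor has valuation $\len\mathcal Q$, so $v(\rho)\ge-\len\mathcal Q$.

In $\mathcal Q$, the gradient parts at ordinary nodes are killed by $t^{C_1db}$. Outside $J_j$, the jets of $G_jH_1(\OO)$ lie in these gradient parts. By Lemmas \ref{lem:sep}(2) and \ref{lem:all}, the image of $J_j$ in $\mathcal Q$ therefore has length at most $3\bigl((C_1+2C_2)db+2\zeta d\alpha_j\bigr)$. Let $c_S$ be the length of the cokernel of $\mathrm{ev}:H_d(\OO)\to\bigoplus_{i\in S}J_i$. Summing over $j\notin S$, we obtain
\begin{equation}\label{eq:cS}
-v(\rho)\le\len\mathcal Q\le c_S+37\zeta dA.
\end{equation}

\emph{Step 2: proof of (1).}
Since $S$ is $\beta$-free, the partial derivatives of the field $\C(p_S)$ extend to elements of $t^{-\beta}\Theta$. For each $i\in S$ adjoin a pair $z_i$ of variables, with the Gauss valuation, and put $p_i'=p_i+t^\beta z_i$. By Taylor's formula, a polynomial over $\C$ has the same valuation at $(p_i')_{i\in S}$ as at $(p_i)_{i\in S}$. This applies to the minors of $\mathrm{ev}$. So we may compute $c_S$ with the points $p_i'$.

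Choose a primitive $G\in H_{d-1}(K(z))$ that is singular at all the $p_i'$, and put $w_i=v_i(G)/d$. Then $0\le w_i\le\beta$. With the notation of \S\ref{sec:discs}, let $\Lambda=\Lambda_d(0)$ and $\ell=\ell_d(0)$, and define
$$E=\sum_{i\in S}w_i-\frac{2\delta\ell}{d^3}.$$
We have $t^{d\beta}H_d(\OO)\subset\Lambda$, so $\ell\le d^3\beta$ and $E=O_\zeta(A)$. If $b<\xi_0/e$, then $\beta=0$ and hence $E=0$.

Order $S$. Let $G^{(i)}$ be obtained from $G$ by replacing the $z_j$ with $j\ge i$ by new variables $z_j'$, and extend all scalars to $K(z,z')$. The formation of $\Lambda$ commutes with this flat extension. The polynomial $G^{(i)}$ is singular at $p_j'$ for $j<i$, and $v_j(G^{(i)})=dw_j$ for all $j$. Its value at $p_i'$ has valuation $dw_i$, because its coefficients do not involve $z_i$. Multiply each $G^{(i)}$ by $1$, $x-x(p_i')$ and $y-y(p_i')$. We obtain $3|S|$ elements of $\Lambda$ whose jets form a triangular matrix, with determinant of valuation $3d\sum w_i$. So $\mathrm{ev}(\Lambda)$ has colength at most $3d\sum w_i$.

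The kernel $W$ of $\mathrm{ev}$ has rank $N_d-3|S|\le3(\delta-|S|)$. Hence $\mathrm{ev}(H_d)/\mathrm{ev}(\Lambda)\cong H_d/(\Lambda+W)$ has length at least $\ell-3(\delta-|S|)d\beta$. By \eqref{eq:S},
$$c_S\le3d\sum w_i-\ell+6\zeta dA=3dE+O(d^2\beta)+6\zeta dA.$$
Since $d^2\beta=O_\zeta(A)$, inequality (1) follows from \eqref{eq:cS}.

\emph{Step 3: proof of (2).}
Evaluating a basis of $\Lambda_\mu(2\beta)$ on a set $T$ of $N_\mu$ nodes gives
$$v(D_T)+\ell_\mu(2\beta)\ge\sum_{i\in T\cap S}(\mu w_i-2\beta).$$
By Lemma \ref{lem:frob}, $\ell_\mu(2\beta)\le2\mu N_\mu\ell/d^3+O(d^2\beta)$. Now average over $T$.

\emph{Step 4: a smaller ground field.}
Put $m=\lceil1/(\zeta\xi_0)\rceil$, so that $\beta/m\le\zeta b$. This integer does not depend on $d$. Put
$$w_i'=w_i-\frac{2\beta}m,\qquad E_i=w_i'-\frac{\ell_m(2\beta)}{mN_m}.$$
Lemma \ref{lem:frob} gives $w_i-2\ell/d^3\le E_i+O(\zeta)b$.

Assume that the $mw_i'$ lie in the value group, and choose a basis of $\Lambda_m(2\beta)$. Let $K'$ be the algebraic closure in $\widehat K$ of the field generated over $\C$ by $\varpi$ and the $N_m^2$ coefficients of this basis. Let $\OO'$ be its valuation ring, and let $\Lambda'\subset H_m(\OO')$ be the span of the basis. By Hensel's lemma, the residue field $\kappa'$ of $K'$ is algebraically closed in that of $K$. Let $\Theta'\subset\Theta$ consist of the derivations that kill $K'$, and let $a_i$ be the colength of $\Theta'p_i$ in $\OO^2$. We claim that, after removing at most $N_m^2+1$ indices from $S$, we get a set $S'$ with
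\begin{equation}\label{eq:ai}
\sum_{i\in S'}a_i\le A.
\end{equation}

Indeed, the dual of $\Theta'$ is obtained from $\Omega$ by dividing at most $N_m^2+1$ times by a primitive vector $\eta$. Consider one such step, and independent vectors $u_1,\dots,u_l$ with saturated span $U$. If $\bar\eta\notin\bar U$, the valuation of their exterior product does not change. Otherwise, a projection onto $U$ sends $\eta$ to a primitive vector $\sum c_ju_j$, and $v(c_j)\le0$ for some $j$. Then $v(\eta\wedge\bigwedge_{i\ne j}u_i)\le v(\bigwedge_iu_i)$. So after omitting at most one vector, the valuation does not increase. Apply this to the $dx_i,dy_i$ with $i\in S$, omitting both members of a pair whenever one is omitted. We have $a(S)\le A$, and the valuation of an exterior product is at least the sum of the valuations of its factors. This proves \eqref{eq:ai}.

Since $w_i\le\beta=O_\zeta(A/\delta)$ and $\ell\ge0$, we have $E\le\sum_{i\in S'}E_i+O(\zeta)A$. Write $\langle\cdot\rangle$ for the mean over $S'$. It remains to prove that
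\begin{equation}\label{eq:goal}
\langle E_i\rangle\le\tfrac5{16}\langle a_i\rangle.
\end{equation}

\emph{Step 5: each node determines a linear lattice.}
For $i\in S'$ consider
$$U_i=\{P\in H_1(K'):v(P(p_i))\ge0\},\qquad U_i^{(m)}=\{P\in H_m(K'):v(P(p_i))\ge0\}.$$
They are lattices by Lemma \ref{lem:izumi}. Define $\sigma_i$ and $\sigma_i^{(m)}$ by
$$\len\bigl(U_i/H_1(\OO')\bigr)=3\sigma_i,\qquad\len\bigl(U_i^{(m)}/H_m(\OO')\bigr)=mN_m\sigma_i^{(m)}.$$
Choose a basis $1,X,Y$ of $U_i$. The polynomials of degree at most $m$ in $X,Y$ over $\OO'$ form the lattice $\Sym^mU_i\subset U_i^{(m)}$. It contains $H_m(\OO')$ with colength $mN_m\sigma_i$.

Let $q=(X(p_i),Y(p_i))$. The span of $\Theta'q$ has colength $a_i-3\sigma_i\ge0$. By the choice of the basis, $\bar q$ lies on no line defined over $\kappa'$. So $\bar q$ is a generic point, over $\kappa'$, of the plane or of an irreducible curve of degree at least $2$. The polynomials in $H_m(\kappa')$ of multiplicity at least $j$ at $\bar q$ therefore form a space of dimension at most $N_{m-2j}$, and there are none except $0$ if $2j>m$. Hence the multiplicities of the members of any basis add up to at most
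$$\sum_{1\le j\le m/2}N_{m-2j}\le\frac12\sum_{j=1}^mN_{m-j}=\frac{mN_m}6.$$
Apply Lemma \ref{lem:izumi} to a basis of $\Sym^mU_i$ that diagonalizes its inclusion in $U_i^{(m)}$. We get
\begin{equation}\label{eq:sigma}
\sigma_i\le\sigma_i^{(m)}\le\sigma_i+\frac{a_i-3\sigma_i}6=\frac{\sigma_i}2+\frac{a_i}6.
\end{equation}
The lattice $U_i^{(m)}$ also contains $t^{-mw_i'}\Lambda'$, with colength $mN_m(\sigma_i^{(m)}-E_i)$. In particular $E_i\le\sigma_i^{(m)}$. (Here $t^r$ stands for any element of $K'$ of valuation $r$.)

\emph{Step 6: comparison of these lattices.}
Put $\eps_i=a_i/3-E_i$. We use the metric $\dist(\Lambda_1,\Lambda_2)=\len\bigl((\Lambda_1+\Lambda_2)/(\Lambda_1\cap\Lambda_2)\bigr)$ on lattices. The two inclusions in Step 5, together with \eqref{eq:sigma}, give
$$\dist\bigl(t^{mw_i'}\Sym^mU_i,\ \Lambda'\bigr)\le mN_m\bigl(2\sigma_i^{(m)}-\sigma_i-E_i\bigr)\le mN_m\eps_i.$$
For $i,j\in S'$, some basis of $U_j$ is obtained from a basis of $U_i$ by scaling with $t^{\gamma_0},t^{\gamma_1},t^{\gamma_2}$, where $\gamma_0\le\gamma_1\le\gamma_2$. The distance from $\Sym^mU_i$ to $t^r\Sym^mU_j$ is $\sum|r+\alpha\cdot\gamma|$, summed over $\alpha\in\Z_{\ge0}^3$ with $|\alpha|=m$. The mean of $|\alpha_0-\alpha_2|$ is at least $m/3$. Pairing $(\alpha_0,\alpha_1,\alpha_2)$ with $(\alpha_2,\alpha_1,\alpha_0)$, we see that this distance is at least $mN_m(\gamma_2-\gamma_0)/6$ for every $r$. The triangle inequality now gives
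$$\gamma_2-\gamma_0\le6(\eps_i+\eps_j).$$

Let $g_j$ be the matrix whose rows are a basis of $U_j$, so $v(\det g_j)=-3\sigma_j$. Put $\psi_{ij}=v\bigl(g_j(1,x_i,y_i)^T\bigr)+\sigma_j$. Then $\sum_{i=1}^\delta\psi_{ij}\le0$ by \eqref{eq:ss}. We always have $\psi_{ij}\ge-2\sigma_j$. For $i\in S'$ we have $\sigma_j=\sigma_i-(\gamma_0+\gamma_1+\gamma_2)/3$, and so
$$\psi_{ij}\ge\gamma_0+\sigma_j\ge\sigma_i-6(\eps_i+\eps_j).$$
Sum over $i$ and average over $j\in S'$. Since $2(\delta-|S'|)\le|S'|/7$, we find $\langle\sigma_i\rangle\le12\langle\eps_i\rangle+\langle\sigma_i\rangle/7$, that is, $\langle\sigma_i\rangle\le14\langle\eps_i\rangle$. By \eqref{eq:sigma},
$$\langle E_i\rangle\le\frac{\langle\sigma_i\rangle}2+\frac{\langle a_i\rangle}6\le7\Bigl(\frac{\langle a_i\rangle}3-\langle E_i\rangle\Bigr)+\frac{\langle a_i\rangle}6.$$
This is \eqref{eq:goal}.
\end{proof}

\section{Severi varieties of general type}\label{sec:main}

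\subsection{The pluricanonical forms}
Since $3\sqrt3>5$, we can fix a positive integer $L=L(C)$ with
$$\sqrt3\,(3L-3.1)>5L+24C+2.$$
Put $\eps=L/d$ and
$$\omega=s^{1-\eps}\,\rho^{\eps}\,h^{\eps(c-1)/(2\delta)}\,D^{\eps'}.$$
This is a formal section of a twist of $K_\Sigma$, of degree $0$ in $f$. We choose $\eps'\in\Q$ so that its degree in each $p_i$ is $-1/10$. By \S\ref{sec:sections},
\begin{equation}\label{eq:eps}
\eps'\,\frac{\mu N_\mu}\delta=3L-3.1+O(1/d),\qquad\text{hence}\qquad\eps'd\ge5L+24C+1.
\end{equation}

\begin{prop}\label{prop:regular}
If $d$ is large, then $v(\omega)\ge1$ for every valuation $v$ constructed in Proposition \ref{prop:gauge}.
\end{prop}

We have $v(h)\ge0$. So Theorem \ref{thm:estimates}(1),(2) and \eqref{eq:eps} give
$$v(\omega)\ge A-3.1E-O(\zeta)A.$$
Note that $1-3.1\cdot\frac5{16}=\frac1{32}$. By Theorem \ref{thm:estimates}(3) we can fix $\zeta$, depending only on $C$, such that for large $d$
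\begin{equation}\label{eq:large}
v(\omega)\ge A/40,\qquad\text{and}\qquad v(\omega)\ge2A/3\ \text{ if }E=0.
\end{equation}
This proves Proposition \ref{prop:regular} when $A\ge40$.

\subsection{Valuations of small discrepancy}
We return to the field $K$ and the notation of the proof of Proposition \ref{prop:gauge}. Extend $\tau$ to $K$ so that it fixes $u$. Let $\nu=\sum(k-1)$, where $k$ runs over the lengths of the cycles of $\pi$. The next lemma plays the role of the Reid--Tai criterion.

\begin{lem}\label{lem:inertia}
Suppose that $A<40$. Then $e$ is bounded by an absolute constant, $\tau p_i=p_{\pi(i)}$ for all $i$, and $A\ge(1-2c/\delta)\nu$.
\end{lem}

\begin{proof}
Consider a cycle of length $k$. The homogeneous coordinates of its points $p_i^0$ have the same valuations, so these points are integral in a common standard chart. Each affine coordinate takes on them values $t^rz,\,t^r\tau z,\dots,t^r\tau^{k-1}z$, with $z=\sum_{l<k}z_lt^{l/k}$ and $z_l\in K_0$. These values are $\C$-linear combinations of the elements $t^{r+l/k}z_l$. The nonzero ones among the latter have distinct nonnegative valuations in $r+\frac1k\Z$. Hence the exterior product of the differentials of any $k'$ of the values has valuation at least $k'(k'-1)/(2k)$. Omitting one factor lowers this bound by less than $1$.

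The forms $dx_i,dy_i$ are $\OO$-linear combinations of the differentials of the coordinates of $p_i^0$ and of the eight entries of $u$. So if $T$ meets each cycle in $k'$ indices, then
$$a(T)\ge\sum_{\text{cycles}}\frac{k'(k'-1)}k-8.$$
A given pair of indices lies in a fraction at least $1-2c/\delta$ of the sets $T$ of size $|I|$. So \eqref{eq:mean} gives $A\ge(1-2c/\delta)\nu-8$. Thus $\nu\le49$. It follows that $e$ is bounded and that $\pi$ moves at most $98$ indices.

Suppose that $r_0,r_1,r_2$ in \eqref{eq:basis} are not all congruent modulo $\Z$. If $\pi(i)=i$, then $q_i$ is defined over $K_0$, so the reduction of $p_i^0$ lies on a coordinate line. This gives at least $\delta/10$ disjoint triples of nodes with collinear reductions. Each triple $T$ has $a(T)\ge1/e$, by \eqref{eq:dist} and Lemma \ref{lem:izumi}. Then \eqref{eq:mean} gives $A\ge(1-3c/\delta)\delta/(10e)$, which is absurd for large $d$.

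So \eqref{eq:basis} is a scalar multiple of a basis of $K_0^3$, and $\tau p_i=p_{\pi(i)}$. The first computation now applies directly to the $x_i$ and $y_i$, without the loss of $8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
We may assume that $A<40$. Then $e$ is bounded and $b<40/\delta$, so $E=0$. By \eqref{eq:large} we may even assume that $A<3/2$. By Lemma \ref{lem:inertia}, either $\pi$ is trivial and $e=1$, or $\pi$ is a transposition, say $(1\,2)$, and $e=2$.

By \eqref{eq:mean}, a set $T$ of at most four indices has $a(T)<2$. We combine this with \eqref{eq:dist}. If $\pi$ is trivial, then the reductions $\bar p_i$ are distinct. If $\pi=(1\,2)$, then $v(p_1-p_2)\in\frac12+\Z$. In this case $v(p_1-p_2)=\frac12$ and $a(\{1,2\})\ge1$, and no other two reductions coincide.

For large $d$ both $C_1db$ and $C_2db$ are less than $1/2$. So the matrices $\Hess_i$ at ordinary nodes are invertible over $\OO$. Moreover, the separators of Lemma \ref{lem:all} have order $0$ for $j$ outside the set $B=\{j:\alpha_j>0\}$. This set has at most $18$ elements, and it contains $1$ and $2$ if $\pi=(1\,2)$. Apply Lemma \ref{lem:sep}(3) to the complement of $B$, and multiply by squares of linear forms through the nodes of $B$. We obtain the following.
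\begin{itemize}
\item[$(*)$] For every $j$ fixed by $\pi$ there is a polynomial in $H_{d-1}(\OO)$ that is a unit at $p_j$, vanishes on $Y_i$ for all $i\ne j$, and is singular at $p_i$ for all $i\in B\setminus j$.
\end{itemize}

\emph{Case 1: $\pi$ is trivial.}
By $(*)$ and Lemma \ref{lem:sep}(2), the map \eqref{eq:jac} is surjective. So $\rho$ is a unit times a product of $n$ differentials of elements of $\OO$. It is thus regular along the divisor, which means that $v(\rho)\ge1$. The translates of $s_0$ are regular as well, so $A\ge1$. Since $v(h),v(D)\ge0$, we get $v(\omega)\ge1$.

\emph{Case 2: $\pi=(1\,2)$.}
Restrict \eqref{eq:jac} to $\eta_1=\eta_2=0$. By $(*)$, the image still contains $J_j$ for all $j\ne1,2$. So the cokernel is that of $H_d(\OO)\to J_1\oplus J_2$. To compute it, take affine coordinates over $\OO$ in which $p_1=(0,0)$ and $p_2=(z,0)$, with $v(z)=\frac12$. The jets of $1,x,y,x^2,x^3,xy$ have determinant $\pm z^5$. Hence the Jacobian matrix has a maximal minor of valuation at most $5/2$ that avoids the columns of $p_1$ and $p_2$. Therefore
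$$v(\rho)\ge a(\{1,2\})-\tfrac52\ge-\tfrac32.$$
We have $v(D_T)\ge\frac12$ whenever $1,2\in T$, so $v(D)\ge\frac12-O(1/d)$. Finally $A\ge1-2c/\delta\ge1-12C/d$. By \eqref{eq:eps},
$$v(\omega)\ge(1-\eps)\Bigl(1-\frac{12C}d\Bigr)-\frac{3\eps}2+\frac{\eps'}2-O(d^{-2})\ge1+\frac{\eps'd-5L-24C}{2d}-O(d^{-2})\ge1.\qedhere$$
\end{proof}

\subsection{The Kodaira dimension}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $m$ be large and sufficiently divisible. Let $Q$ be a polynomial on $(\Pro^2)^\delta$ of multidegree $(m/10,\dots,m/10)$ that is invariant under $\Sd\times\SL$. Then $Q\omega^m$ has degree $0$ in $f$ and in each $p_i$. So it is an invariant $m$-canonical form on $\Sigma$, and it defines a rational $m$-canonical form on $M$.

We have $v(Q)\ge0$. By Propositions \ref{prop:gauge} and \ref{prop:regular}, this form has valuation at least $m$ at every divisorial valuation of $\C(M)$ with value group $\Z$. It is therefore regular on every smooth projective model of $M$.

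For large $m$ the polynomials $Q$ embed the quotient $(\Pro^2)^\delta/\!\!/(\Sd\times\SL)$, which separates stable orbits. The nodes of the general curve form a stable configuration, since no three of them are collinear. By Treger's theorem they determine the curve. Hence the $m$-canonical map of $M$ is birational onto its image.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The variety $V$ dominates $M$, which has positive dimension and is not uniruled. This gives the first assertions. For the last one, apply Theorem \ref{thm:main} with $C=1$ and $\delta=\lfloor d(d+3)/6\rfloor+1$, and recall that $V_{d,\delta}$ is rational for all smaller $\delta$.
\end{proof}

\end{document}
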